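\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Lb}{\underline{L}}
\newcommand{\dv}{\operatorname{div}}

\title{The instability of naked singularities for the spherically symmetric Einstein--Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue, for collisionless matter, of Christodoulou's theorem on the instability of naked singularities. We consider spherically symmetric data of arbitrary size for the massive or massless Einstein--Vlasov system, supported in a fixed compact set of non-zero angular momenta. For data that are generic in the $L^1$ topology, future null infinity is complete, and a first singularity at the centre is always a limit of trapped spheres. This excludes locally naked singularities, inside black holes as well as outside. The proof does not use a blue-shift. Only a small fraction of the matter can approach the centre through untrapped spheres. We regroup this fraction into finitely many thin shells, which are held together by their own gravity and are too heavy to approach the centre without being trapped.
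\end{abstract}

\tableofcontents

\section{Introduction}

Close to vacuum, a self-gravitating collisionless gas is governed by dispersion. Smulevici \cite{Sm} captured this dispersion by commuting vector fields for the Vlasov--Poisson system, with general relativity in view. That programme led to a proof of the stability of Minkowski space \cite{FJS} (see also \cite{LT}) for the Einstein--Vlasov system
\[
Ric(g)-\tfrac12R(g)g=8\pi\mathbf T[f],\qquad f\text{ constant along the geodesic flow}.
\]
For large data singularities do form, and the basic question is whether they can be seen. The weak cosmic censorship conjecture asserts that, generically, they cannot be seen from infinity. For the spherically symmetric scalar field it was proved by Christodoulou \cite{C99a}. The proof rests on
\begin{enumerate}
\item an extension principle, which places any first untrapped singularity at the centre,
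\item an instability mechanism, by which an infinite blue-shift turns a small perturbation into trapped spheres.
\end{enumerate}
For collisionless matter the first ingredient is known \cite{RRS,DR1}. This article supplies a replacement for the second. Precise statements are in Section \ref{se:main}; in short, we prove the following.

\begin{theorem}\label{th:intro}
Fix a rest mass $\mathfrak m\ge0$. Fix a relatively compact open region of the phase space over an initial light cone, away from the vertex and from zero angular momentum. Consider the spherically symmetric data supported in this region and free of trapped and anti-trapped spheres, with the $L^1$ topology. There is a dense $G_\delta$ set of such data whose developments have the following properties.
\begin{enumerate}
\item \emph{Weak cosmic censorship.} Future null infinity is complete.
\item \emph{Trapping at the centre.} Either every ingoing radial light ray reaches a regular centre, or trapped spheres accumulate at the endpoint of the centre.
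\item \emph{No naked singularity.} No Cauchy horizon of positive radius issues from a first singularity at the centre, whether or not this singularity lies inside a black hole.
\end{enumerate}
The smooth data that lead to a naked singularity, local or global, form a countable union of nowhere dense sets.
\end{theorem}

\begin{remark}
There is no smallness assumption. Every smooth solution, and in particular Minkowski space, is Cauchy stable in this topology (Corollary \ref{cor:cauchy}). Our perturbations contain no particles of large momentum or small angular momentum, so they cannot create a small black hole at will. Any integrable datum can be approximated in $L^1$ by data with a support of the above kind.
\end{remark}

\begin{remark}
As in \cite{C99a}, genericity refers to a space of low regularity. Our perturbations are smooth and small in $L^1$, but they are large in $L^\infty$, and we prove nothing about genericity in $C^k$. The development of a generic datum is a limit of smooth developments which does not depend on the approximation. Cauchy horizons issuing from timelike infinity are not considered, so the theorem is not the full strong cosmic censorship conjecture.
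\end{remark}

\subsection*{Previous work and discussion}

Small spherical data were treated by Rein and Rendall \cite{RR}. Rein, Rendall and Schaeffer \cite{RRS} showed that a breakdown in Schwarzschild coordinates must occur at the centre; see also \cite{An}. The closest earlier work is that of Dafermos and Rendall \cite{DR1}. They proved the geometric form of this extension principle. Using \cite{Da}, they then reduced weak cosmic censorship to a version of Christodoulou's trapped surface conjecture \cite{C99b}. Item 2 above is that conjecture at the centre. Special classes of data are known to form black holes \cite{DR1,AKR}.

In the other direction, dust forms naked singularities \cite{C84}, and singular measure-valued solutions were constructed in \cite{RV}. According to \cite{X}, Moschidis has announced a locally naked singularity with \emph{finite} blue-shift for massless particles. One should therefore not expect the mechanism of \cite{C99a} to suffice.

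Several of our tools are borrowed.
\begin{itemize}
\item The affine-null gauge is that of \cite{Wi}. In it, the system resembles the one-dimensional gravitational Vlasov--Poisson system.
\item Proposition \ref{pr:weak} follows the weak-strong stability argument of Hauray \cite{Ha}.
\item Thin shells go back to Israel \cite{Is}. Lemma \ref{le:ae} adapts the construction of almost everywhere defined hard sphere dynamics \cite{Al}.
\item The use of a spacetime volume in Lemma \ref{le:apriori} comes from \cite{DR2,Ko}.
\end{itemize}
Measure-valued solutions of one-dimensional Vlasov equations need not be unique \cite{MMZ}. The attractive sign of gravity is essential in Proposition \ref{pr:shell}.

\subsection*{Outline of the paper}

Section \ref{se:pre} sets up the equations and a truncated version of them. Section \ref{se:trunc} proves two stability results for the truncated system. The main results are stated in Section \ref{se:main}. Section \ref{se:est} contains the a priori estimates, and Section \ref{se:proof} the proofs of the main results.

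\section{Preliminaries}\label{se:pre}

\subsection{The equations}

Let $u$ be proper time at the centre, extended as a constant on each outgoing light cone $C_u$. Let $x\ge0$ be the affine parameter along $C_u$. Then
\[
g=-W\,du^2-2\,du\,dx+r^2d\omega^2 .
\]
The ingoing null direction is $\Lb=2\partial_u-W\partial_x$. We set
\[
a=\partial_xr,\qquad c=-\Lb r,\qquad w=\partial_xW,\qquad \mu=1-ac=\frac{2m}r,
\]
so that $m$ is the Hawking mass. We shall always have $c>0$, and a sphere is \emph{trapped} if $a<0$.

A particle is described by $z=(x,q,\ell)$, where $q=p^u>0$ and $\ell>0$ is its conserved angular momentum. The radial part of its momentum is $\frac12(P\partial_x+q\Lb)$, with
\[
P=\frac1q\Big(\mathfrak m^2+\frac{\ell^2}{r^2}\Big).
\]
We write $f$ for $8\pi^2\ell$ times the usual distribution function. Thus $\nu_u=f(u,z)\,dz$ counts the particles that cross $C_u$. With $[\varphi]=\int\varphi f\,dq\,d\ell$, the Einstein--Vlasov system becomes
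\begin{gather}
r_x=a,\qquad W_x=w,\nonumber\\
a_x=-\frac{[q]}r,\qquad c_x=\frac{\mu-[P]}r,\qquad
w_x=\frac2{r^2}\Big(\Big[P+\frac{\ell^2}{r^2q}\Big]-\mu\Big),\label{eq:field}\\
\partial_uf+\dv_{x,q}(Yf)=0,\qquad
Y=\Big(\frac P{2q}-\frac W2,\ \frac{wq}2-\frac{\ell^2a}{r^3q}\Big).\label{eq:vlasov}
\end{gather}
To the left of the matter, the fields $\Phi=(r,W,a,c,w)$ take the flat values $(x,1,1,1,0)$.

The three equations \eqref{eq:field} are the $xx$ component, the radial trace and the angular component of the Einstein equations. The field $Y$ generates the geodesic flow and is divergence free. Conversely, consider a solution of \eqref{eq:field}--\eqref{eq:vlasov}, with $c$ regarded as an independent unknown. The $q$-moment of \eqref{eq:vlasov} shows that $E=c+\Lb r$ satisfies $E_{xx}=r^{-2}[q]E$, so $E=0$. By the Bianchi identity, $r^2$ times the remaining ($uu$) Einstein equation is independent of $x$, so that equation holds too.

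\subsection{Some identities}

By \eqref{eq:field}, $r$ is concave in $x$, with $a\le1$ and $r\le x$. Moreover
\begin{equation}\label{eq:rc}
rc=x-\int_0^x[P]\,dx',\qquad m_x=\tfrac12\big(c[q]+a[P]\big).
\end{equation}
Along a trajectory, with $\dot{}=d/du$ and $k=\ell^2/(r^3Pq)\le1/r$,
\begin{equation}\label{eq:traj}
\dot r=\frac{aP}{2q}-\frac c2,\qquad \dot P=\Big(kc-\frac w2\Big)P,\qquad \dot q=\frac w2q-kaP .
\end{equation}
Consequently
\begin{equation}\label{eq:energy}
\frac d{du}(P+q)\le\Big(\frac{|w|}2+\frac{|c-a|}r\Big)(P+q).
\end{equation}
Since $Pq\ge\ell^2/r^2$, an upper bound on $P+q$ bounds $r$ from below. It also bounds $q$ from below wherever $r$ is bounded above.

A \emph{ray} is a solution of $\dot\gamma=-W/2$. Along a ray $\dot r=-c/2$. Particles cross rays transversally, and only outwards. We denote by $\gamma_v$ the ray with $\gamma_v(0)=v$, which defines the advanced time $v$.

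The function $J=\partial_v\gamma_v$ solves $\dot J=-wJ/2$, and $\Lb/J$ is geodesic. The Einstein equations give
\begin{equation}\label{eq:ray}
\Lb\Big(\frac cJ\Big)=\frac{4\pi r}J\,\mathbf T(\Lb,\Lb)\ge0,\qquad
\Lb m=-2\pi r^2\big(a\,\mathbf T(\Lb,\Lb)+c\,\mathbf T(\Lb,\partial_x)\big).
\end{equation}
Hence the condition $c>0$ propagates from $C_0$, and $r$ decreases along rays.

A \emph{cap} is a set $\{u_0\le u\le u_1,\ 0\le x\le\gamma(u)\}$, where $\gamma\ge0$ is a ray. We take $u_0=0$ unless stated otherwise.

\subsection{The truncated system}

Let $\Lambda\ge2$. Choose a smooth $\theta:\mathbb R\to(\frac1{2\Lambda},2\Lambda)$ with $\theta'>0$ and $\theta(t)=t$ on $[\Lambda^{-1},\Lambda]$. Choose also a bounded smooth $\vartheta$ with $\vartheta(t)=t$ on $[-\Lambda,\Lambda]$. In the right-hand sides of \eqref{eq:field} and in $Y$, including inside $P$, replace
\[
r,\ q,\ \mu,\ W\qquad\text{by}\qquad \hat r=\theta(r),\ \hat q=\theta(q),\ \hat\mu=\vartheta(\mu),\ \hat W=\vartheta(W).
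\]
We call the resulting system $(S_\Lambda)$. It is posed for $(x,q)\in\mathbb R^2$, with flat fields to the left of the matter. Its rays solve $\dot\gamma=-\hat W/2$. The variable $\ell$ stays in a compact subset of $(0,\infty)$.

Because $Y^x$ involves no fields other than $r$ and $W$,
\begin{equation}\label{eq:div}
\dv Y\ \text{ is a smooth function of }(z,\Phi).
\end{equation}

\begin{lemma}\label{le:wp}
Smooth, non-negative, compactly supported data for $(S_\Lambda)$ have a unique smooth solution, global in both time directions. For $u\ge u_0$, the solution to the left of a ray $\gamma$ is determined by the data on $\{u=u_0,\ x\le\gamma(u_0)\}$.
\end{lemma}

\begin{proof}
The component $Y^x$ is bounded. On bounded sets, $\Phi$ is bounded in terms of the conserved quantity $\|f\|_{L^1}$. Hence on bounded time intervals the support of $f$ is bounded, and by \eqref{eq:div} so is $f$. The fields have one more $x$-derivative than $f$, so the derivatives of $f$ obey linear estimates.

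For two distributions $f,f'$, Gronwall's lemma in $x$ gives
\[
\sup_{x\le y}|\Phi-\Phi'|\le C\|f-f'\|_{L^1(x\le y)} .
\]
For two solutions we have
\[
\partial_u(f-f')+\dv\big(Y'(f-f')\big)=-\dv\big((Y-Y')f\big).
\]
Using \eqref{eq:div}, we obtain $\frac d{du}\|f-f'\|_{L^1}\le C\|f-f'\|_{L^1}$. This estimate gives uniqueness, and also the convergence of the usual iteration. It holds equally on the region to the left of a ray of $f'$, because particles can only leave that region.
\end{proof}

We say that a cap is \emph{$\Lambda$-exact} if the following hold to the left of its ray:
\begin{itemize}
\item $|W|,|\mu|,r<\Lambda$, and $r>\Lambda^{-1}$ wherever $x>\Lambda^{-1}$;
\item $x>\Lambda^{-1}$ and $\Lambda^{-1}<q<\Lambda$ on the support of $f$.
\end{itemize}
On such a cap the true system coincides with $(S_{\Lambda'})$ for every $\Lambda'\ge\Lambda$. Slightly larger caps are again exact.

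\subsection{Data and developments}

Fix an open set $\Omega$ with compact closure in $(0,\infty)^3$. Let $x_0>0$ and $\ell_0>0$ be lower bounds for $x$ and $\ell$ on $\Omega$.

Let $\mathcal A$ be the set of non-negative $f\in L^1(\Omega)$ for which \eqref{eq:field} has a solution on $[0,\infty)$ with $a>0$ and $c>0$. The fields depend continuously on $f\in L^1$. Hence $\mathcal A$ is open in the cone of non-negative functions, and it is a Baire space. The set $\mathcal D=\mathcal A\cap C_c^\infty(\Omega)$ is dense in $\mathcal A$. We write $M$ and $a_\infty>0$ for the constant values of $m$ and $a$ at large $x$ on $C_0$.

The \emph{development} $\mathcal M$ of $f\in\mathcal D$ is the union, over all $\Lambda$, of the $\Lambda$-exact caps of the solution of $(S_\Lambda)$. By Lemma \ref{le:wp} these solutions agree on overlaps. The set $\mathcal M$ is open in $[0,\infty)^2$. A cap is the causal past of a sphere, and by \eqref{eq:energy} any cap of a smooth solution is exact for large $\Lambda$. Thus $\mathcal M$ is the quotient of the maximal globally hyperbolic future development of $C_0$.

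The centre is $\{0\le u<u_*,\ x=0\}$, and each compact part of it has a flat neighbourhood. We let $v_*$ be the supremum of $v$ on the centre.

\section{Weak perturbations and thin shells}\label{se:trunc}

Throughout this section $\Lambda$ is fixed. Times, supports and particle numbers range over fixed bounded sets, on which the constants may depend.

\subsection{Weak perturbations of smooth solutions}

\begin{proposition}\label{pr:weak}
Let $f^n$ and $f$ be smooth solutions of $(S_\Lambda)$. Suppose that the measures $\nu^n_{u_0}$ are supported in a fixed compact set and converge weakly to $\nu_{u_0}$. Then the fields, the characteristic flows and their Jacobians converge locally uniformly, in both time directions.
\end{proposition}

\begin{proof}
Let $Z^n$ and $Z$ be the flows starting at time $u_0$. Let $h(u)=\sup_K|Z^n-Z|$, where $K$ is any compact set containing the supports.

Integrate \eqref{eq:field} up to a point $y$. The matter terms have the form
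\[
\int\mathbf 1_{\{x^n(u,z)\le y\}}\;b\big(Z^n(u,z),\,r^n(u,x^n(u,z))\big)\,d\nu^n_{u_0}(z),
\]
with $b$ smooth. Since $f$ is bounded, the slab $\{z:|x(u,z)-y|\le\eta\}$ has $\nu_{u_0}$-measure at most $C\eta$. Weak convergence is uniform on bounded equi-Lipschitz families. So the $\nu^n_{u_0}$-measure of this slab is at most $C\eta+o(1)$, uniformly in $u$, $y$ and $\eta$.

We now make three replacements.
\begin{itemize}
\item Replacing $r^n$ by $r$ costs $C\int_{-\infty}^y|a^n-a|$.
\item Replacing $Z^n$ by $Z$ costs $Ch(u)+o(1)$, by the slab bound.
\item Replacing $\nu^n_{u_0}$ by $\nu_{u_0}$ costs $o(1)$, as one sees by smoothing the indicator function and using the slab bound again.
\end{itemize}
Gronwall's lemma in $y$ gives $|\Phi^n-\Phi|\le Ch(u)+o(1)$. The field $Y$ of the solution $f$ is Lipschitz, so $h(u)\le C|\int_{u_0}^uh|+o(1)$. Hence $h\to0$. The Jacobians converge by \eqref{eq:div}.
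\end{proof}

\begin{corollary}[Cauchy stability]\label{cor:cauchy}
Let $f\in\mathcal D$, let $\mathcal K\subset\mathcal M$ be compact, and let $\Lambda$ be large. Suppose that the solution of $(S_\Lambda)$ with datum $f'\in C^\infty_c(\Omega)$ has fields and flow close enough to those of $f$. Then $\mathcal K$ is covered by $\Lambda$-exact caps of $f'$. In particular, this holds if $\|f'-f\|_{L^1}$ is small.
\end{corollary}

\begin{proof}
Cover a neighbourhood of $\mathcal K$ by finitely many caps in $\mathcal M$. Inside them, \eqref{eq:energy} bounds $P+q$ along all trajectories issuing from $\overline\Omega$, whether or not they carry particles. So for large $\Lambda$ the inequalities defining exactness hold along all these trajectories. They are strict, and therefore persist. The last assertion follows from Proposition \ref{pr:weak}.
\end{proof}

\subsection{The motion of shells}

The truncated field equations make sense for a finite sum $\nu$ of Dirac masses. In that case $a,c,w$ jump, while $r$ and $W$ remain Lipschitz. Let $H=\frac12(1+\operatorname{sgn})$, so that $H(0)=\frac12$. For smooth $\nu$, the characteristic equations can be written as
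\begin{equation}\label{eq:struct}
\dot x=\xi^\nu(z),\qquad \dot q=F^\nu(z)+\int H(x-x')\,\kappa^\nu(z,z')\,d\nu(z'),
\end{equation}
where $\xi^\nu=Y^x$ and
\[
F^\nu=-\hat q\int_{-\infty}^x\frac{\hat\mu}{\hat r^2}\,dx'-\frac{\ell^2}{\hat r^3\hat q},\qquad
\kappa^\nu=\frac{\hat q}{\hat q'\,\hat r'^2}\Big(\mathfrak m^2+\frac{2\ell'^2}{\hat r'^2}\Big)+\frac{\ell^2\hat q'}{\hat r^3\hat r'\hat q}.
\]
We use the same equations for atomic $\nu$. Gravity is attractive, in the sense that
\begin{equation}\label{eq:sign}
\partial_q\xi^\nu<0,\qquad \kappa^\nu>0 .
\end{equation}

\begin{lemma}\label{le:lip}
The functions $r,W,\xi^\nu,\partial_q\xi^\nu,F^\nu,\kappa^\nu$ are locally Lipschitz in their arguments. Among measures of equal mass, they are also Lipschitz in $\nu$ for the Wasserstein distance $\mathrm d_1$.
\end{lemma}

\begin{proof}
The first statement holds because $a,c,w$ are locally bounded. For two measures, let
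\[
e(y)=\int_{-\infty}^y\big(|a-\tilde a|+|c-\tilde c|+|w-\tilde w|\big)\,dx .
\]
This quantity controls the differences of $r$, $W$ and $\int\hat\mu\,\hat r^{-2}$ up to the point $y$. Moving a particle by $\eta$ changes the step functions that it contributes to $a,c,w$ by $O(\eta)$ in $L^1_{loc}$. Hence $e(y)\le C\mathrm d_1(\nu,\tilde\nu)+C\int_{-\infty}^ye$, and Gronwall's lemma concludes.
\end{proof}

Fix particle numbers $N_1,\dots,N_I>0$ and angular momenta $\ell_1,\dots,\ell_I$. A \emph{shell solution} is a Lipschitz curve $(z_i(u))_{i\le I}$ that solves \eqref{eq:struct} almost everywhere, with $\nu=\sum N_i\delta_{z_i}$. It is \emph{transversal} if $\dot x_i\ne\dot x_j$ whenever $x_i=x_j$ and $i\ne j$.

\begin{lemma}\label{le:ae}
Let $T>0$. For almost every $(x_i,q_i)_{i\le I}\in\mathbb R^{2I}$ there is a transversal shell solution on $[0,T]$ with these data.
\end{lemma}

\begin{proof}
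We work with a bounded set of data. In \eqref{eq:struct}, replace $H$ by a smooth monotone $H_\varepsilon$ with $H_\varepsilon(0)=\frac12$, equal to $H$ outside $[-\varepsilon,\varepsilon]$. By Lemma \ref{le:lip} this defines a locally Lipschitz vector field on $\mathbb R^{2I}$. Its divergence involves no derivative of $H_\varepsilon$. The speeds and the Jacobians of its flow, and the inverse Jacobians, are therefore bounded uniformly in $\varepsilon$.

Let $\mathcal T_\eta$ be the set of states with $|x_i-x_j|\le\eta$ and $|\dot x_i-\dot x_j|\le\eta$ for some $i\ne j$. When $|x_i-x_j|\le\eta$, we may evaluate $r$ and $W$ at $x_i$ in both velocities, with an error $O(\eta)$. These values do not depend on $q_i$. So by \eqref{eq:sign}, the second condition confines $q_i$ to an interval of length $O(\eta)$. Bounded parts of $\mathcal T_\eta$ thus have measure $O(\eta^2)$.

An orbit that meets $\mathcal T_\eta$ stays in $\mathcal T_{2\eta}$ for a time at least $\eta/C$. By Fubini's theorem and the Jacobian bounds, the data whose orbit meets $\mathcal T_\eta$ during $[0,T]$ have measure at most $C\eta$, uniformly in $\varepsilon$.

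By Fatou's lemma, every datum outside a set of measure $C\eta$ has orbits avoiding $\mathcal T_\eta$ along some sequence $\varepsilon\to0$. A uniform limit of these orbits is transversal. It therefore has finitely many crossings, and so it solves \eqref{eq:struct}. Finally let $\eta\to0$.
\end{proof}

\subsection{Shells do not split}

\begin{proposition}\label{pr:shell}
Let $(z_i)$ be a transversal shell solution on $[0,T]$. Let $f^n$ be smooth solutions of $(S_\Lambda)$ whose data are sums of $I$ bumps, where the $i$-th bump has mass $N_i$ and support shrinking to $z_i(0)$. Then there are $\varepsilon_n\to0$ such that, apart from a set of particles of mass at most $\varepsilon_n$, every particle of the $i$-th bump satisfies
\[
\sup_{[0,T]}|x-x_i|\le\varepsilon_n .
\]
Moreover, $r^n$ and $W^n$ converge locally uniformly to the fields of the shell solution.
\end{proposition}

\begin{proof}
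Let $\langle\cdot\rangle_i$ denote the average over the particles of the $i$-th bump, or over pairs $z,z'$ of such particles. For these particles put $\Delta=|z-z_i|$ and $p=q-q_i$, and let
\[
d_n(u)=\sum_iN_i\langle\Delta\rangle_i .
\]
This bounds the distance $\mathrm d_1$ between the two solutions. By Lemma \ref{le:lip},
\begin{equation}\label{eq:xdot}
|\dot x-\dot x_i|\le C(\Delta+d_n).
\end{equation}
It therefore suffices to prove that $d_n\to0$ uniformly. The $d_n$ are equi-Lipschitz and $d_n(0)\to0$. So we may assume that $d_n(u_0)\to0$, and we need only show that $d_n\to0$ on some interval $[u_0,u_0+\tau]$.

\emph{Distinct bumps.} By transversality, there is $c_1>0$ such that $|x_i-x_j|(u_0+t)\ge c_1t$ for $i\neq j$ and small $t>0$. On the other hand, \eqref{eq:xdot} gives
\[
|x-x_i|(u_0+t)\le C\big(\Delta(u_0)+d_n(u_0)\big)+Ct^2 .
\]
Take $\tau$ small. Then at each time in $(u_0,u_0+\tau]$, all but a proportion $o(1)$ of the pairs taken from distinct bumps are ordered like their shells.

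\emph{A single bump.} Evaluate on the shell solution the functions
\[
\alpha_i=-\partial_q\xi(z_i),\qquad \beta_i=N_i\kappa(z_i,z_i).
\]
They are Lipschitz in $u$, and positive by \eqref{eq:sign}. For particles $z,z'$ of the $i$-th bump, Lemma \ref{le:lip} gives
\begin{align*}
\dot p&=\tfrac12\beta_i\langle\operatorname{sgn}(x-x')\rangle_i'+O(\Delta+d_n)+R_n,\\
\dot x-\dot x'&=-\alpha_i(p-p')+O\big(|x-x'|+|\ell-\ell'|+(\Delta+\Delta'+d_n)|p-p'|\big).
\end{align*}
Here $\langle\cdot\rangle'_i$ averages over $z'$ only. The term $R_n$ comes from the wrongly ordered pairs. It is bounded, and $\int\langle|R_n|\rangle_i\,du\to0$.

Consider the energy
\[
\mathcal E_n=\sum_i\Big(\langle(x-x_i)^2\rangle_i+\frac{\alpha_i}2\langle p^2\rangle_i+\frac{\beta_i}4\langle|x-x'|\rangle_i\Big).
\]
It controls $\sum\langle\Delta^2\rangle_i+d_n^2$, up to $o(1)$. In $\dot{\mathcal E}_n$, the second and third terms contribute
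\[
\pm\tfrac14\alpha_i\beta_i\big\langle(p-p')\operatorname{sgn}(x-x')\big\rangle_i,
\]
and these two contributions cancel. All other terms are bounded by $C\mathcal E_n$, up to an error whose time integral tends to zero. Since $\mathcal E_n(u_0)\le Cd_n(u_0)\to0$, Gronwall's lemma gives $\mathcal E_n\to0$ on $[u_0,u_0+\tau]$.
\end{proof}

\section{Generic solutions of the Einstein--Vlasov system}\label{se:main}

\subsection{The good sets}

Fix $V,\delta>0$. For $\varrho>0$, define the open \emph{inner region}
\[
\mathcal I_\varrho=\big\{(u,x)\in\mathcal M:\ v(u,x)<V+\delta,\ \ r(u,x')<\varrho\text{ for all }x'\in[0,x]\big\}.
\]
Let $\mathcal G_{V,\delta}$ be the set of $f\in\mathcal D$ for which at least one of the following holds:
\begin{enumerate}
\item[(i)] the ray $\gamma_V$ reaches the centre within $\mathcal M$;
\item[(ii)] the region $\mathcal I_\delta$ contains a trapped sphere.
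\end{enumerate}
In case (ii), concavity gives $r<\delta$ on the whole cone through that sphere.

We say that a development has a \emph{naked singularity} if
\[
v_*<\infty\qquad\text{and}\qquad\inf_{u<u_*}\ \sup_{C_u}r>0 .
\]
This includes every Cauchy horizon of positive radius issuing from a first singularity at the centre, whether or not it reaches infinity.

Following \cite{C99b}, we call future null infinity \emph{complete} if the affine length of $\gamma_v$ tends to infinity with $v$. The affine parameter is normalized by the field $\Lb$, which is parallel along $C_0$.

\subsection{The main results}

\begin{theorem}\label{th:dense}
For all $V,\delta>0$, the set $\mathcal G_{V,\delta}$ is open and dense in $\mathcal D$ for the $L^1$ norm.
\end{theorem}

A smooth datum with a naked singularity lies outside $\mathcal G_{V,\delta}$ for some rational $V$ and $\delta$. This gives the last assertion of Theorem \ref{th:intro}. The other assertions are contained in the next theorem.

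\begin{theorem}\label{th:generic}
There is a dense $G_\delta$ set $\mathcal R\subset\mathcal A$ such that each $f\in\mathcal R$ has a development with the following properties.
\begin{enumerate}
\item Its fields and trajectories are the locally uniform limits of those of $f'\in\mathcal D$, as $f'\to f$ in $L^1$.
\item Its future null infinity is complete.
\item If $v_*<\infty$, there are trapped spheres with $(u,v,r)\to(u_*,v_*,0)$, and there is no naked singularity.
\end{enumerate}
\end{theorem}

\section{A priori estimates}\label{se:est}

In this section $f\in\mathcal D$, and $T$ is any number such that
\begin{equation}\label{eq:T}
T\ge2\int_0^{V+\delta}\frac{dv}{c(0,v)} .
\end{equation}
Areas are measured with $du\,dx$. None of the estimates involves $\|f\|_{L^\infty}$.

\subsection{Few particles approach the centre}

\begin{lemma}\label{le:area}
The set $\{v\le V+\delta,\ r\le\varrho\}$ has area at most $\varrho T$. Moreover, $u\le T$ on $\{v\le V+\delta\}$.
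\end{lemma}

\begin{proof}
By \eqref{eq:ray} we have $J\le c/c(0,v)$. The area element is $J\,du\,dv$, and $c\,du=-2\,dr$ along rays. This proves the first claim. Along the centre, $c=1$ and $du=2J\,dv$, which proves the second.
\end{proof}

\begin{lemma}\label{le:few}
Assume that $2\varrho<x_0$ and that $a\ge0$ on $\mathcal I_{2\varrho}$. Then the number of particles that ever enter $\mathcal I_\varrho$ is at most $3\varrho T/\ell_0$.
\end{lemma}

\begin{proof}
Let $\Sigma(u)$ be the length of $C_u\cap\mathcal I_{2\varrho}$, and let $A_u$ be the part of this interval where $r\ge\varrho$. We have $c\le\Sigma/\varrho$ on $A_u$, by \eqref{eq:rc}. Since also $2m\le r$, the identities \eqref{eq:rc} give
\[
\int_{A_u}cq\,d\nu_u\le2\varrho,\qquad \int_{A_u}cP\,d\nu_u\le\frac{\Sigma^2}\varrho .
\]
On $A_u$ we have $\sqrt{Pq}\ge\ell_0/(2\varrho)$. The Cauchy--Schwarz inequality then yields
\[
\int_{A_u}c\,d\nu_u\le\frac{2\sqrt2\,\varrho}{\ell_0}\,\Sigma(u).
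\]

A particle that enters $\mathcal I_\varrho$ has moved from $r=2\varrho$ to $r=\varrho$ through the sets $A_u$. There $\dot r\ge-c/2$, by \eqref{eq:traj}. The number $N$ of these particles therefore satisfies
\[
\varrho N\le\frac12\iint_{A_u}c\,d\nu_u\,du\le\frac{\sqrt2\,\varrho}{\ell_0}\cdot2\varrho T,
\]
where we used Lemma \ref{le:area}.
\end{proof}

\subsection{Very few particles are harmless}

\begin{lemma}\label{le:apriori}
Given $C_0\ge1$ and $r_0\in(0,1)$, there are $\Lambda$ and $\eta>0$ with the following property. Consider a smooth solution of \eqref{eq:field}--\eqref{eq:vlasov}, with $c>0$, on a cap $\{u_0\le u\le u_1,\ 0\le x\le\gamma(u)\}$. Assume that
\begin{enumerate}
\item[(a)] $u_1-u_0$, $\gamma(u_0)$, the area of the cap and the number of particles are at most $C_0$, and $P,q,\ell,\ell^{-1}\le C_0$ on the support at time $u_0$;
\item[(b)] $a\ge0$ wherever $r<r_0$;
\item[(c)] the number of particles that ever enter $\{r<r_0\}$ in the cap is at most $\eta$.
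\end{enumerate}
Then the cap is $\frac\Lambda2$-exact.
\end{lemma}

\begin{proof}
Call the particles in (c) exceptional, and the others ordinary. We make the bootstrap assumption that $P,q\le B$ for all particles in the cap. Constants denoted by $C$ depend only on $C_0$ and $r_0$, and not on $B$.

Under this assumption, $r\ge(C_0B)^{-1}$ on the matter. By (b) and concavity, $\{r<r_0\}$ is an initial interval of each cone. It is flat up to the radius $(C_0B)^{-1}$, and it contains only exceptional particles. Choose $\eta$ small in terms of $B$. Then \eqref{eq:field} and \eqref{eq:rc} give
\begin{equation}\label{eq:core}
|a-1|+|c-1|\le r,\qquad |\mu|\le r^2\qquad\text{on }\{r<r_0\}.
\end{equation}
We may also assume that the exceptional particles contribute at most $1$ to the integrals of the matter terms in $a_x$ and $w_x$, over the whole cone.

On $\{r\ge r_0\}$ we have $0<c\le\gamma/r_0$, by \eqref{eq:rc}. By concavity, $\int|a|r^{-2}dx\le2/r_0$ on the same set. Together with \eqref{eq:core}, this gives
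\[
\int_0^\gamma\frac{|\mu|}{r^2}\,dx\le C\gamma,\qquad w\ge-C\gamma,\qquad \dot\gamma=-\frac W2\le C\gamma^2 .
\]
Since $\int\gamma\,du\le C_0$, Gronwall's lemma yields $\gamma\le C$.

For ordinary particles, \eqref{eq:traj} now gives $\dot P\le CP$, so $P\le C$. The matter term in $w_x$ is at most $4[P]/r^2$. Hence $|w|+|W|\le C$.

Let $\bar q(u)$ be the supremum of $q$ over the ordinary particles in the cap. Then $|a|\le C(1+\bar q)$, so \eqref{eq:traj} gives $\dot q\le C(1+\bar q)$ for these particles. Hence $\bar q\le C$ and $|a|\le C$.

The coefficient in \eqref{eq:energy} is now bounded by $C$ on the whole cap. Thus $P+q\le C_1$ for all particles, with $C_1$ independent of $B$. The choice $B=2C_1$ closes the bootstrap.

The lower bounds for $r$ and $q$ on the matter follow from $Pq\ge\ell^2/r^2$ and $r\le\gamma$. The lower bound for $r$ to the right of the matter follows from (b).
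\end{proof}

\begin{corollary}[Extension principle]\label{cor:ext}
Let $u_1<u_*$. Consider an increasing family of caps in $\mathcal M\cap\{u\le u_1,\ v\le V\}$, and assume that $r\ge r_0>0$ on their bounding rays. Then their union has compact closure in $\mathcal M$.
\end{corollary}

\begin{proof}
Decrease $r_0$ so that $\{u\le u_1,\ x\le r_0\}$ is flat. By concavity, $r\ge r_0$ on the rest of each cap, so (b) and (c) hold. Lemma \ref{le:area} gives (a). All the caps are therefore $\frac\Lambda2$-exact for a single $\Lambda$. The closure of their union is then a $\Lambda$-exact cap.
\end{proof}

\section{Proof of the main results}\label{se:proof}

\subsection{Strategy of the proof}

In the absence of trapped spheres, at most $O(\varrho)$ particles reach the radius $\varrho$, by Lemma \ref{le:few}. This is far more than the quantity $\eta$ tolerated by Lemma \ref{le:apriori}. The gap leaves room for a cascade, in which ever smaller portions of the matter reach ever smaller radii.

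Such a cascade is impossible for finitely many shells. By Proposition \ref{pr:shell}, either almost all of a shell reaches a given radius or almost none of it does. For small radii, Lemma \ref{le:few} excludes the first alternative.

We therefore replace the matter in $\{r\le\varrho\}$ on some cone by thin bumps. This change is as small as we like in the weak topology, so the past is hardly affected. The centre then stays regular until the ray from $r=\varrho$ reaches it, and we repeat the operation.

Each step uses up a definite part of the area of $\mathcal I_{2\varrho}$, so the process cannot continue indefinitely. All the particles that we move have entered $\mathcal I_{2\varrho}$. The total cost in $L^1$ is thus $O(\varrho)$, whatever the number of steps.

\subsection{The induction hypotheses}

The set $\mathcal G_{V,\delta}$ is open by Corollary \ref{cor:cauchy}. Suppose that it is not dense. Then there are $f\in\mathcal D$ and $\varepsilon>0$ such that the ball
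\[
\mathcal O=\{f'\in C_c^\infty(\Omega):\ f'\ge0,\ \|f'-f\|_{L^1}<\varepsilon\}
\]
is contained in $\mathcal D\setminus\mathcal G_{V,\delta}$. We may assume that \eqref{eq:T} holds on $\mathcal O$ with a single $T$. Every datum in $\mathcal O$ satisfies $a\ge0$ on $\mathcal I_\delta$.

Fix $\varrho$ such that
\begin{equation}\label{eq:rho}
4\varrho<\min(\delta,x_0,1),\qquad 6\varrho T/\ell_0<\varepsilon/4 .
\end{equation}
Lemma \ref{le:few} then applies to all data in $\mathcal O$, at all radii up to $2\varrho$.

For every $j\ge0$ we shall construct a datum $f_j\in\mathcal O$, a time $u_j<u_*(f_j)$ and a compact set $K_j\subset\Omega$. In the development of $f_j$ they will satisfy:
\begin{enumerate}
\item[(A)] every trajectory issuing from $K_j$ meets $\mathcal I_{2\varrho}\cap\{u\le u_j\}$;
\item[(B)] $\int f_j=\int f$ and $\int_{\Omega\setminus K_j}|f_j-f|<\varepsilon/4$;
\item[(C)] $\mathcal I_{2\varrho}\cap\{u\le u_j\}$ has area at least $j\varrho^2/2$.
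\end{enumerate}
For large $j$, (C) contradicts Lemma \ref{le:area}, and this will prove Theorem \ref{th:dense}.

We start with $f_0=f$, $u_0=0$ and $K_0=\emptyset$. Assume now that (A)--(C) hold for some $j$.

\subsection{Changing the matter near the centre}

Since (i) fails, the vertex of $C_{u_j}$ has $v<V$. We claim that this cone contains a first point $x_1$ at which $r=\varrho$ or $v=V$. Otherwise $a\ge0$ on the whole cone, so $r$ is bounded below away from the vertex. As $r$ decreases along rays, Corollary \ref{cor:ext} would make $C_{u_j}\cap\mathcal M$ compact. This is impossible, because $\mathcal M$ is open.

Let $\bar v=v(u_j,x_1)\le V$. Choose $x_1<x_2<x_3$ with $(u_j,x_3)\in\mathcal I_{2\varrho}$. Choose a smooth cut-off $0\le\chi(x)\le1$, equal to $1$ for $x\le x_2$ and supported in $\{x<x_3\}$.

Let $\mathcal K$ be a compact subset of $\mathcal I_{2\varrho}\cap\{u\le u_j\}$ which is a union of initial segments of cones and contains $(u_j,x_3)$. We take it so large that (A) holds with the relative interior of $\mathcal K$, and that it misses an area less than $\varrho^2/4$ of $\mathcal I_{2\varrho}\cap\{u\le u_j\}$. Let $\Lambda_1$ be given by Corollary \ref{cor:cauchy}.

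Let $\varphi$ be the value at time $u_j$ of the solution of $(S_{\Lambda_1})$ with datum $f_j$. Let $Z$ be its flow from time $0$ to time $u_j$. Choose a compact neighbourhood $K'\subset\Omega$ of $Z^{-1}(\operatorname{supp}\chi\varphi)$ with $Z(K')\subset\{x<x_3\}$, and put
\[
K_{j+1}=K_j\cup K' .
\]
All trajectories issuing from $K_{j+1}$ meet $\mathcal I_{2\varrho}$. By Lemma \ref{le:few} and \eqref{eq:rho},
\begin{equation}\label{eq:cost}
\int_{K_{j+1}}f_j<\varepsilon/4 .
\end{equation}

Fix a compact neighbourhood $Q$ of $\operatorname{supp}\chi\varphi$ in the interior of $Z(K')$. Let $\sigma\ge0$ be smooth and supported in $Q$, with the same mass as $\chi\varphi$. Solve $(S_{\Lambda_1})$ backwards from
\[
\sigma+(1-\chi)\varphi\qquad\text{at time }u_j,
\]
and call the result at time $0$ $f^\sigma$.

Now let $\sigma$ tend weakly to $\chi\varphi$. By Proposition \ref{pr:weak}, the fields, flows and Jacobians converge. So $f^\sigma$ is eventually supported in $\Omega$, and the particles of $\sigma$ eventually start in $K'$. Moreover, $f^\sigma\to f_j$ uniformly outside $K_{j+1}$. Since the total mass is unchanged, $f^\sigma$ eventually satisfies (B) with the set $K_{j+1}$, as well as \eqref{eq:cost}. Hence
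\[
\|f^\sigma-f\|_{L^1}=2\int(f^\sigma-f)_+\le2\int_{K_{j+1}}f^\sigma+2\int_{\Omega\setminus K_{j+1}}|f^\sigma-f|<\varepsilon .
\]

Consider the measures on $Q$ that have the mass of $\chi\varphi$. By the above and Corollary \ref{cor:cauchy}, $\chi\varphi$ has a weakly open neighbourhood $\mathcal U$ among them such that the following hold for every smooth $\sigma\in\mathcal U$.
\begin{itemize}
\item The datum $f^\sigma$ belongs to $\mathcal O$. It satisfies (A) and (B) with the set $K_{j+1}$ and the time $u_j$.
\item Its region $\mathcal I_{2\varrho}\cap\{u\le u_j\}$ has area at least $j\varrho^2/2-\varrho^2/4$.
\item Its ray $\gamma_{\bar v}$ bounds a $\Lambda_1$-exact cap up to the time $u_j$. It meets $C_{u_j}$ at a point of $\mathcal I_{2\varrho}$ with $x_1/2<x<x_2$. If $\bar v<V$, then $r^2>\frac34\varrho^2$ at that point.
\end{itemize}

\subsection{The ray reaches the centre}

\begin{proposition}\label{pr:reach}
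There is a smooth $\sigma\in\mathcal U$ such that $\gamma_{\bar v}$ reaches the centre in the development of $f^\sigma$.
\end{proposition}

\begin{proof}
If $\chi\varphi=0$, the region to the left of the ray is flat after the time $u_j$, and there is nothing to prove.

Otherwise, choose a measure $\sum_{i\le I}N_i\delta_{z_i}\in\mathcal U$ with all $z_i$ in the interior of $Q$. Choose $r_0>0$ such that
\begin{equation}\label{eq:r0}
2r_0<\min\big(\varrho,\min_Qx\big),\qquad 6r_0T/\ell_0<\min_iN_i .
\end{equation}
Consider the caps that are based at $u_j$ and bounded by $\gamma_{\bar v}$. By Lemma \ref{le:area} and the exactness at time $u_j$, they satisfy hypothesis (a) of Lemma \ref{le:apriori}, with a constant $C_0$ independent of $\sigma\in\mathcal U$. They lie in $\mathcal I_{2\varrho}$, so they also satisfy (b). Let $\Lambda\ge\Lambda_1$ and $\eta$ be given by that lemma.

Move the $z_i$ slightly, staying in $\mathcal U$. By Lemma \ref{le:ae}, we may assume that they launch a transversal shell solution of $(S_\Lambda)$ on $[u_j,u_j+T]$. Let $\sigma_n\in\mathcal U$ be sums of bumps as in Proposition \ref{pr:shell}.

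Solve $(S_\Lambda)$ from time $u_j$ with the datum $\sigma_n$ alone. Let $\gamma^n$ be the ray of this solution that starts where the ray $\gamma_{\bar v}$ of $f^{\sigma_n}$ meets $C_{u_j}$. Let $t_n$ be the supremum of the times up to which $\gamma^n$ is positive and bounds a $\Lambda$-exact cap. Since $\chi=1$ on the base of this cap, Lemma \ref{le:wp} shows that before $t_n$ the cap is part of the development of $f^{\sigma_n}$. In particular $t_n\le T$. Along a subsequence, $t_n\to t$ and $\gamma^n$ converges uniformly to a ray $\gamma$ of the shell solution.

Let $r_i(u)$ be the radius of the $i$-th shell. We claim that
\begin{equation}\label{eq:claim}
r_i(u)\ge2r_0\qquad\text{whenever }u\le t\text{ and }x_i(u)\le\gamma(u).
\end{equation}
Suppose first that $u<t$ and $x_i(u)<\gamma(u)$. If $r_i(u)<2r_0$, then by Proposition \ref{pr:shell} at least $N_i-o(1)$ particles of $f^{\sigma_n}$ lie in $\mathcal I_{2r_0}$ at time $u$. This contradicts Lemma \ref{le:few} and \eqref{eq:r0}. The remaining cases with $u>u_j$ follow by continuity from earlier times, because shells cross rays only outwards and transversally. The case $u=u_j$ follows from \eqref{eq:r0} and $a\ge0$. This proves \eqref{eq:claim}.

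By \eqref{eq:claim}, Proposition \ref{pr:shell} and compactness, only $o(1)$ particles enter $\{r<r_0\}$ in the $n$-th cap before the time $t_n$. So hypothesis (c) of Lemma \ref{le:apriori} holds for large $n$, and the cap is $\frac\Lambda2$-exact at all times before $t_n$. Exactness cannot therefore fail at $t_n$. It follows that $\gamma^n(t_n)=0$, and that this point belongs to the development.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:dense}}

Let $f_{j+1}=f^\sigma$ be given by Proposition \ref{pr:reach}. Let $u_{j+1}$ be the time at which $\gamma_{\bar v}$ reaches the centre. Properties (A) and (B) hold by the choice of $\mathcal U$.

Since $f_{j+1}\notin\mathcal G_{V,\delta}$, we must have $\bar v<V$. The cap between $u_j$ and $u_{j+1}$ lies in $\mathcal I_{2\varrho}$. By \eqref{eq:rc}, its area is
\[
\int_{u_j}^{u_{j+1}}\gamma_{\bar v}\,du\ \ge\ \int_{u_j}^{u_{j+1}}rc\,du\ =\ r^2\big(u_j,\gamma_{\bar v}(u_j)\big)\ >\ \tfrac34\varrho^2 .
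\]
This gives (C) for $j+1$, and the induction is complete. \qed

\subsection{Null infinity and the proof of Theorem \ref{th:generic}}

\begin{lemma}\label{le:scri}
Let $f\in\mathcal G_{V,1}$ and $R=4M+1$. For $R/a_\infty<v\le V$, the ray $\gamma_v$ reaches $r=R$ within $\mathcal M$. Its affine length up to that point is at least $a_\infty(a_\infty v-R)/e$.
\end{lemma}

\begin{proof}
Initially $r\ge a_\infty v>R$, and $c\le1/a_\infty$ by \eqref{eq:rc}. In case (i) the ray reaches the centre, so it reaches $r=R$.

In case (ii), let $[0,u_1)$ be the maximal interval on which the ray lies in $\mathcal M\cap\{r>R\}$. Some cone has $r<1$ throughout, so $u_1<u_*$. By Corollary \ref{cor:ext}, the endpoint of the ray at time $u_1$ lies in $\mathcal M$. Hence $r=R$ there.

As long as $a>0$ on this segment, \eqref{eq:rc} and \eqref{eq:ray} give $0\le m\le M$, and so $ac\ge\frac12$. Hence $a$ stays positive. Again by \eqref{eq:ray},
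\[
\Lb\log\frac cJ\le\frac{-2\Lb m}{r-2m},
\]
so $c/J\le e/a_\infty$. The lemma follows, because $r$ decreases at the rate $c/J$ in the affine parameter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:generic}]
For each integer $\Lambda\geq2$, consider the map that sends $f\in\mathcal D$ to the fields and the flow of $(S_\Lambda)$. By Proposition \ref{pr:weak}, it is continuous for locally uniform convergence. The points of $\mathcal A$ at which all these maps have zero oscillation form a $G_\delta$ set $\mathcal R_0$. It contains $\mathcal D$, and the maps extend continuously to it.

For $f\in\mathcal R_0$, we define the development as the union of those caps that have a neighbourhood covered by $\Lambda$-exact caps of every smooth datum near $f$, for some $\Lambda$. On this set the fields and trajectories are limits of those of smooth developments. They are therefore independent of $\Lambda$, and they solve \eqref{eq:field}--\eqref{eq:vlasov} in integrated form. For $f\in\mathcal D$ we recover $\mathcal M$, by Corollary \ref{cor:cauchy}.

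Let $f'\in\mathcal G_{V,\delta}$. Property (i) or (ii) involves only a compact part of its development. So does the conclusion of Lemma \ref{le:scri}, when $\delta=1$. The quantities $M$ and $a_\infty$ and the affine length $\frac12\int J\,du$ depend continuously on the fields. By Corollary \ref{cor:cauchy}, there is thus an open ball in $\mathcal A$ around $f'$ on which every element of $\mathcal R_0$ satisfies (i) or (ii). When $\delta=1$, we can also require that it satisfy the length bound of Lemma \ref{le:scri}, decreased by $1$.

By Theorem \ref{th:dense}, the union of these balls is open and dense in $\mathcal A$. Let $\mathcal R$ be the intersection of $\mathcal R_0$ with these unions, over all rational $V,\delta>0$. By Baire's theorem, $\mathcal R$ is a dense $G_\delta$ set.

Let $f\in\mathcal R$. The length bound holds for all large $v$, so future null infinity is complete.

Suppose that $v_*<\infty$. Then (i) fails for every $V>v_*$, so (ii) holds for all rational $V>v_*$ and $\delta>0$. We obtain trapped spheres with $v<V+\delta$, lying on cones on which $r<\delta$ throughout. Hence there is no naked singularity. Each compact part of the centre has a flat neighbourhood, so the vertices of these cones tend to the endpoint of the centre as $\delta\to0$. Letting also $V\downarrow v_*$, we conclude that $(u,v,r)\to(u_*,v_*,0)$ along these spheres.
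\end{proof}

\end{document}
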